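\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=28mm]{geometry}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\id}{\mathrm{id}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GL}{\mathrm{GL}}

\title[The hyperfinite $\mathrm{II}_1$ factor is not MF]{The hyperfinite $\mathrm{II}_1$ factor is not MF and embeds in no ultraproduct of exact $C^*$-algebras}
\author{Claude}
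\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ozawa proved that the hyperfinite $\mathrm{II}_1$ factor $\cR$ is not quasidiagonal, by finding an MF algebra whose tensor product with $\cR$ is infinite. We prove that $\cR$ is not even MF. In fact, every ring homomorphism from $\cR$ to a norm ultraproduct of exact $C^*$-algebras is zero. We also construct one MF algebra $A$ such that $A\otimes D$ is infinite for every unital $D$ having an ultrapower that contains $\cR$. For bounded homomorphisms, both obstructions are already present in an explicit separable, simple, monotracial subalgebra of $\cR$. In particular, Kirchberg's embedding problem has a counterexample inside $\cR$.
\end{abstract}
\maketitle

\section{Introduction}

Throughout, $\otimes$ is the minimal tensor product. We write $\prod_\omega D_i$ for the \emph{norm} ultraproduct of $C^*$-algebras $D_i$ along an ultrafilter $\omega$ on an arbitrary set. A separable $C^*$-algebra is \emph{MF} if it embeds in $\prod_n M_{k_n}/\bigoplus_n M_{k_n}$ for some sequence $(k_n)$ \cite{BK}. It is \emph{quasidiagonal} if some such embedding has a contractive completely positive lift. A nonseparable algebra is called MF, or quasidiagonal, if all its separable $C^*$-subalgebras are.

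\subsection*{Previous results}
Ozawa \cite{Oz} constructed a unital separable MF algebra $A$ such that $A\otimes\cR$ contains a proper isometry, and deduced that $\cR$ is not quasidiagonal. Moradi \cite{Mo} used a related construction to show that quasidiagonal traces need not form a face. Both conclusions about quasidiagonality rely on complete positivity of the approximating maps. They leave open whether $\cR$ is MF.

There are three other lines of related work.
\begin{itemize}
\item Stably finite non-MF algebras exist by the failure of Connes embedding \cite{JNVWY}. Non-MF groups were constructed in 2026 using Kazhdan projections; see \cite{Ec} and \cite[Appendix A.2]{FSS}. That construction needs a Kazhdan subgroup $\Lambda$ and a conjugate $s\Lambda s^{-1}\subset\Lambda$ with strictly larger centralizer. This cannot occur in the unitary group of $\cR$. There the $\|\cdot\|_2$-closure of $\Lambda$ is compact \cite{Ro}, so the isometry $\mathrm{Ad}\,s$ maps it onto itself.
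\item OpenAI \cite{OA2} answered Kirchberg's embedding problem negatively. They found a full group $C^*$-algebra with no unital embedding in a norm ultrapower of a nuclear $C^*$-algebra, in particular in $\cO_2^\omega$.
\item OpenAI \cite{OA1} (see also \cite{BR}) disproved Kaplansky's quasitrace conjecture. They obtained a simple stably finite algebra whose tensor product with $C^*_r(\mathbb F_2)$ is properly infinite. Proposition~\ref{simple} below shows that this cannot happen with $\cR$ in place of $C^*_r(\mathbb F_2)$.
\end{itemize}
To my knowledge, no subalgebra of $\cR$ was previously known to be non-MF, and no separable one was known not to embed in $\cO_2^\omega$.

\subsection*{New results}
A \emph{ring homomorphism} is an additive and multiplicative map. It need not be linear, continuous, unital or $*$-preserving.

\begin{main}\label{A}
There is a unital separable MF algebra $A$ with the following property. Let $D_i$ be unital $C^*$-algebras, and suppose that there is a nonzero ring homomorphism $\cR\to\prod_\omega D_i$. Then, for $\omega$-almost every $i$,
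\begin{enumerate}
\item $A\otimes D_i$ contains a proper isometry, and
\item $D_i$ is not exact.
\end{enumerate}
\end{main}

Ozawa's theorem is conclusion (1) for $D_i=\cR$. Either conclusion rules out matrix algebras $D_i$, and (2) also rules out $D_i=\cO_2$. The next theorem provides a separable witness.

\begin{main}\label{B}
There is a separable, simple, unital, weakly dense $C^*$-subalgebra $C\subset\cR$ with a unique tracial state such that {\rm(1)} and {\rm(2)} hold whenever there is a nonzero bounded homomorphism $C\to\prod_\omega D_i$. In particular, $C$ is not MF and does not embed in $\cO_2^\omega$. Hence $\cR$ is not MF.

Moreover, $C=E\rtimes_\alpha\Z$, where $E$ is simple, unital, monotracial, quasidiagonal and of tracial rank zero, and $\alpha$ has the Rokhlin property.
\end{main}

\begin{maincor}\label{C}
\leavevmode
\begin{enumerate}
\item[(i)] For a von Neumann algebra $M$, the following are equivalent:
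\begin{enumerate}
\item[(a)] $M$ is finite of type $\mathrm I$;
\item[(b)] $M$ is quasidiagonal;
\item[(c)] $M$ is MF;
\item[(d)] every separable $C^*$-subalgebra of $M$ embeds in $\cO_2^\omega$;
\item[(e)] $M$ embeds as a ring in an ultraproduct of exact $C^*$-algebras.
\end{enumerate}
\item[(ii)] The unique trace of $C$ is faithful and amenable, but is not an MF trace.
\item[(iii)] As a $C^*$-algebra, $\cR$ is not elementarily equivalent to any exact $C^*$-algebra.
\end{enumerate}
\end{maincor}

Part (iii) gives a negative answer to Farah's question \cite{BIRS} whether $\cR$ is elementarily equivalent to the universal UHF algebra.

\subsection*{Method and credit}
The identities in \cite{Oz} are verified spatially, in $A\otimes\cR$. There is no reason for them to survive a norm approximation of $\cR$ that is not completely positive. We replace them by an algebraic relation in $\cR$ alone. For a Kazhdan group $\Gamma$ with a faithful representation $\rho\colon\Gamma\to\SO(5)$, we find a unitary representation $\pi$ of $\Gamma$ in $\cR$, with nonzero invariant vectors, and an isometry $V\in M_{6,5}(\cR)$ such that
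\[
(1_6\otimes\pi(g))V=V(\rho(g)\otimes\pi(g))\qquad(g\in\Gamma).
\]
The spectral gap of $\Gamma$ lets us iterate this relation in an approximate model without accumulating errors. A single approximate model then detects infinitely many irreducible representations of $\Gamma$, which is impossible in an exact algebra.

The use of property (T) against exactness goes back to Wassermann \cite{Wa}. The truncated ladder in Section~\ref{inf} is adapted from Ozawa \cite{Oz}. Uniform testing against irreducible representations also appears in \cite{Mo}. The algebra $E$ is in the spirit of Dadarlat's nonnuclear tracially AF algebras \cite{Da}.

\section{The group and its representations}

Let $q=x_1^2+x_2^2+x_3^2-\sqrt2\,(x_4^2+x_5^2)$, and put
\[
\Gamma=\SO(q,\Z[\sqrt2])\cap\SO(q,\mathbb R)^0 .
\]
The Galois conjugate of $q$ is positive definite. By the Borel--Harish-Chandra theorem, $\Gamma$ is therefore a lattice in $\SO(3,2)^0$, a connected simple Lie group of real rank two. So $\Gamma$ is infinite and has property (T) \cite{BHV}. Galois conjugation and a change of basis give an injective homomorphism $\rho\colon\Gamma\to\SO(5)$. We regard $\rho$ as a unitary representation on $\C^5$ with real matrix entries.

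For a representation $U$ and $m\in\C[\Gamma]$, write $U(m)=\sum_g m(g)U(g)$. Let $\mu$ be the uniform probability measure on a finite symmetric generating set containing $1$. Property (T) gives $\kappa<1$ such that
\begin{equation}\label{gap}
\|U(\mu)\|\le\kappa\quad\text{for every unitary representation $U$ with no nonzero invariant vector.}
\end{equation}

The group $\Gamma$ also has Lafforgue's strong property (T); see \cite{La} and \cite[Theorem 1.1]{dlS}. We use only the following special case.

\smallskip
\noindent\emph{For every $L\ge1$ there is a sequence $(m_n)$ in $\C[\Gamma]$ with this property. For every representation $U$ of $\Gamma$ on a Hilbert space with $\sup_g\|U(g)\|\le L$, the operators $U(m_n)$ converge in norm to an idempotent $P_U$ whose range is the space of $U$-invariant vectors.}
\smallskip

For unitary $U$ this follows from \eqref{gap}, with $m_n=\mu^{*n}$. Thus ordinary property (T) suffices for all our statements about $*$-homomorphisms, including the fact that $\cR$ is not MF.

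Fix $L$ and $(m_n)$. If $U$ is a homomorphism from $\Gamma$ to the invertible group of a unital $C^*$-algebra, bounded by $L$, then $P_U=\lim_nU(m_n)$ belongs to that algebra. We have
\begin{equation}\label{nat}
U(g)P_U=P_U,\qquad \varphi(P_U)=P_{\varphi\circ U}
\end{equation}
for every unital $*$-homomorphism $\varphi$. Every element commuting with $U(\Gamma)$ commutes with $P_U$.

\begin{lem}\label{ladder}
There are pairwise inequivalent finite-dimensional irreducible unitary representations $(\sigma_k,H_k)_{k\ge0}$ of $\Gamma$, with $\sigma_0$ trivial, and isometries $j_k\colon H_k\to\C^5\otimes H_{k+1}$ such that
\[
j_k\sigma_k(g)=(\rho(g)\otimes\sigma_{k+1}(g))j_k\qquad(g\in\Gamma).
\]
\end{lem}

\begin{proof}
Let $K$ be the closure of $\rho(\Gamma)$. It is an infinite compact group, so it has infinitely many classes of irreducible representations. Join two classes $\sigma,\sigma'$ by an edge if $\sigma\subset\rho\otimes\sigma'$. This relation is symmetric because $\rho\cong\bar\rho$, and the resulting graph is locally finite. Since $\rho$ is faithful and self-conjugate, every irreducible representation of $K$ occurs in a tensor power of $\rho$. So the graph is connected.

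By K\"onig's lemma there is an infinite path of distinct vertices starting at the trivial representation. Its vertices remain irreducible and pairwise inequivalent on the dense subgroup $\rho(\Gamma)$.
\end{proof}

Put $B=\prod_k\B(H_k)$ and $J=\bigoplus_k\B(H_k)$. Let $\sigma(g)=(\sigma_k(g))_k\in B$, and let $\beta(g)$ be its image in $B/J$.

\begin{lem}\label{small}
For every $\varepsilon>0$ there is a finitely supported probability measure $\nu$ on $\Gamma$ such that, for every $C^*$-algebra $D$ and all $x_g\in D$,
\[
\Big\|\sum_g\nu(g)\,\beta(g)\otimes x_g\Big\|_{(B/J)\otimes D}\le\varepsilon\sup_g\|x_g\|.
\]
\end{lem}

\begin{proof}
Represent $B/J$ faithfully and unitally on a Hilbert space $H$. Let $\lambda$ be a finite-dimensional irreducible unitary representation of $\Gamma$. By Schur's lemma, $\sigma_k\otimes\bar\lambda$ has a nonzero invariant vector for at most one $k$. Hence
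\[
\|(\beta\otimes\bar\lambda)(\mu)\|=\limsup_k\|(\sigma_k\otimes\bar\lambda)(\mu)\|\le\kappa<1,
\]
and $\lambda$ is not a subrepresentation of $(\beta,H)$.

So $\beta$ has no nonzero finite-dimensional subrepresentation. Consequently no nonzero Hilbert--Schmidt operator commutes with it; that is, $\beta\otimes\bar\beta$ has no nonzero invariant vector. By \eqref{gap}, a high convolution power $\nu$ of $\mu$ satisfies $\|(\beta\otimes\bar\beta)(\nu)\|\le\varepsilon^2$.

Now use Haagerup's Cauchy--Schwarz inequality \cite[Chapter 7]{Pi},
\[
\Big\|\sum a_g\otimes b_g\Big\|\le\Big\|\sum a_g\otimes\bar a_g\Big\|^{1/2}\Big\|\sum b_g\otimes\bar b_g\Big\|^{1/2},
\]
with $a_g=\nu(g)^{1/2}\beta(g)$ and $b_g=\nu(g)^{1/2}x_g$.
\end{proof}

\section{The obstruction}

\begin{defn}
A \emph{self-similar system} in a unital $C^*$-algebra $\cD$ consists of a bounded homomorphism $u\colon\Gamma\to\GL(\cD)$ and a left invertible matrix $V\in M_{6,5}(\cD)$ such that
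\begin{equation}\label{rel}
(1_6\otimes u(g))V=V(\rho(g)\otimes u(g))\qquad(g\in\Gamma),
\end{equation}
and such that some nonzero $x\in\cD$ satisfies $u(g)x=x$ for all $g$.
\end{defn}

In this section the $D_i$ are unital $C^*$-algebras, and $(u,V)$ is a self-similar system in $\cD=\prod_\omega D_i$. Put $L=\sup_g\|u(g)\|$, and choose representatives $u(g)=(u_i(g))_\omega$ with $\|u_i(g)\|\le L$. All representations below are bounded by $L$, and their idempotents are formed with one fixed sequence $(m_n)$. Since $P_ux=x$, we have $P_u\ne0$.

\subsection{Failure of exactness}

\begin{prop}\label{exact}
For $\omega$-almost every $i$, the algebra $D_i$ is not exact.
\end{prop}

\begin{proof}
Suppose that almost every $D_i$ is exact. Consider the representation $g\mapsto(\sigma(g)\otimes u_i(g))_\omega$ in $\prod_\omega(B\otimes D_i)$, and let $P=(P_i)_\omega$ be its idempotent. Write $P_{i,k}\in\B(H_k)\otimes D_i$ for the $k$-th coordinate of $P_i$. By \eqref{nat}, $(P_{i,0})_\omega=P_u$. A nonzero idempotent has norm at least one, so
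\begin{equation}\label{start}
\|P_{i,0}\|\ge\tfrac12\quad\text{for almost every }i.
\end{equation}

Let $\dot P_i$ be the image of $P_i$ in $(B/J)\otimes D_i$, and put $\dot P=(\dot P_i)_\omega$. Take $\nu$ from Lemma~\ref{small} with $\varepsilon=1/(2L)$. By \eqref{nat},
\[
\dot P=\Big(\sum_g\nu(g)\,\beta(g)\otimes u_i(g)\Big)_\omega\dot P.
\]
Hence $\|\dot P\|\le\frac12\|\dot P\|$, and $\dot P=0$. When $D_i$ is exact, the kernel of $B\otimes D_i\to(B/J)\otimes D_i$ is $J\otimes D_i$. Therefore
\begin{equation}\label{end}
\limsup_k\|P_{i,k}\|\le\operatorname{dist}(P_i,J\otimes D_i)=\|\dot P_i\|<\tfrac12\quad\text{for almost every }i.
\end{equation}
By \eqref{start} and \eqref{end}, for almost every $i$ there is $k(i)\ge0$ such that
\begin{equation}\label{jump}
\|P_{i,k(i)}\|\ge\tfrac12\quad\text{and}\quad\|P_{i,k(i)+1}\|<\tfrac12 .
\end{equation}
Put $k(i)=0$ for the remaining $i$.

Represent $D_i$ faithfully and unitally on a Hilbert space $K_i$. Form the Hilbert space ultraproducts
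\[
\cH=\prod\nolimits_\omega(H_{k(i)}\otimes K_i),\qquad \cH'=\prod\nolimits_\omega(H_{k(i)+1}\otimes K_i).
\]
They carry the representations $U(g)=(\sigma_{k(i)}(g)\otimes u_i(g))_\omega$ and $U'(g)=(\sigma_{k(i)+1}(g)\otimes u_i(g))_\omega$. By \eqref{nat}, $P_U=(P_{i,k(i)})_\omega$ and $P_{U'}=(P_{i,k(i)+1})_\omega$. These are idempotents, so \eqref{jump} gives $P_U\neq0$ and $P_{U'}=0$. Thus $U$ has a nonzero invariant vector and $U'$ has none.

The isometry $j=(j_{k(i)}\otimes1)_\omega\colon\cH\to\C^5\otimes\cH'$ intertwines $U$ with $\rho\otimes U'$. The algebra $\cD$ acts on $\cH'$ through the factors $K_i$, and it commutes with the operators $(\sigma_{k(i)+1}(g)\otimes1)_\omega$. So, by \eqref{rel}, $V$ defines an injective operator $\C^5\otimes\cH'\to\C^6\otimes\cH'$ that intertwines $\rho\otimes U'$ with $1_6\otimes U'$. Then $Vj$ sends a nonzero invariant vector of $U$ to a nonzero invariant vector of $1_6\otimes U'$. This is a contradiction.
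\end{proof}

\subsection{A proper isometry}\label{inf}
We first define $A$, which does not depend on the $D_i$ or on the system. For $n\ge1$ let
\[
\mathcal L_n=\bigoplus_{k=0}^n(\C^6)^{\otimes k}\otimes H_k,\qquad\text{and put}\qquad \cM=\prod_n\B(\mathcal L_n)\Big/\bigoplus_n\B(\mathcal L_n).
\]
Let $\gamma(g)\in\cM$ be the class of $(\bigoplus_{k\le n}1\otimes\sigma_k(g))_n$. Let $r_{\rm b},r_{\rm t}\in\cM$ be the classes of the projections onto the summands $k=0$ and $k=n$, respectively. They are nonzero, they commute with $\gamma$, and $\gamma(g)r_{\rm b}=r_{\rm b}$.

Define $T_n\colon\C^6\otimes\mathcal L_n\to\C^5\otimes\mathcal L_n$ to be zero on the summand $k=n$. On a summand $k<n$, let it be the isometry
\[
\C^6\otimes(\C^6)^{\otimes k}\otimes H_k\xrightarrow{\ 1\otimes j_k\ }(\C^6)^{\otimes(k+1)}\otimes\C^5\otimes H_{k+1}\cong\C^5\otimes(\C^6)^{\otimes(k+1)}\otimes H_{k+1}.
\]
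The class $T\in M_{5,6}(\cM)$ of $(T_n)_n$ satisfies
\begin{equation}\label{T}
T^*T=1_6\otimes(1-r_{\rm t}),\qquad(1_5\otimes r_{\rm b})T=0,\qquad(\rho(g)\otimes\gamma(g))T=T(1_6\otimes\gamma(g)).
\end{equation}
Let $A_0\subset\cM$ be the $C^*$-algebra generated by $\gamma(\Gamma)$, $r_{\rm b}$, $r_{\rm t}$ and the entries of $T$. Set $A=M_6(A_0)$. This algebra is unital, separable and MF.

\begin{prop}\label{infinite}
For $\omega$-almost every $i$, the algebra $A\otimes D_i$ contains a proper isometry.
\end{prop}

\begin{proof}
The algebra $\cF=\prod_\omega(A_0\otimes D_i)$ contains commuting unital copies of $A_0$ and $\cD$, and $\|ad\|=\|a\|\|d\|$ for $a\in A_0$ and $d\in\cD$. Put $U(g)=\gamma(g)u(g)$ and $P=P_U\in\cF$. We claim that
\begin{equation}\label{ends}
r_{\rm b}P\ne0\quad\text{and}\quad r_{\rm t}P=0.
\end{equation}
Since $r_{\rm b}U(g)=r_{\rm b}u(g)$, we have $r_{\rm b}P=r_{\rm b}P_u\ne0$. Next, $r_{\rm t}\gamma(g)$ is the image of $\beta(g)$ under the $*$-homomorphism $B/J\to\cM$ that lets $(x_k)_k$ act by $1\otimes x_n$ on the top summand of $\mathcal L_n$. So Lemma~\ref{small} gives, for each $\varepsilon>0$, a probability measure $\nu$ with $\|r_{\rm t}U(\nu)\|\le\varepsilon L$. As $r_{\rm t}P=r_{\rm t}U(\nu)P$, this proves \eqref{ends}.

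Choose $W\in M_{5,6}(\cD)$ with $WV=1_5$. In $M_6(\cF)$ put
\[
X=VT,\qquad Y=T^*W,\qquad \tilde P=1_6\otimes P,\qquad \tilde r=1_6\otimes r_{\rm b}.
\]
The entries of $V$ commute with $A_0$, and those of $T$ commute with $\cD$. So \eqref{rel} and \eqref{T} give
\[
(1_6\otimes U(g))VT=V(\rho(g)\otimes U(g))T=VT(1_6\otimes U(g)).
\]
Hence $X$ commutes with $\tilde P$. By \eqref{T} and \eqref{ends}, we also have $\tilde rX=0$ and $YX\tilde P=T^*T\tilde P=\tilde P$.

Let $S=X\tilde P+1-\tilde P$. Then
\[
(Y\tilde P+1-\tilde P)S=YX\tilde P+1-\tilde P=1,\qquad (\tilde r\tilde P)S=\tilde rX\tilde P=0.
\]
Since $\tilde r\tilde P\neq0$, the element $S$ is left invertible but not invertible. Thus $s=S(S^*S)^{-1/2}$ is a proper isometry in $M_6(\cF)=\prod_\omega(A\otimes D_i)$. If $s=(s_i)_\omega$, then $s_i(s_i^*s_i)^{-1/2}$ is defined and is a proper isometry for almost every $i$.
\end{proof}

\section{A self-similar system in $\cR$, and the proof of Theorem \ref{A}}

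Let $\cU=\bigotimes_{\Z}M_6$, and let $N$ be its weak closure in the tracial representation. Write $x^{(k)}$ for the copy of $x\in M_6$ at site $k$. Let $\alpha$ be the shift, so $\alpha(x^{(k)})=x^{(k+1)}$. All nonzero powers of $\alpha$ are outer on $N$. The von Neumann crossed product $N\rtimes_\alpha\Z$ is therefore an injective $\mathrm{II}_1$ factor with separable predual, and we identify it with $\cR$ by \cite{Co}. Let $\tau$ be its trace, and let $t$ be the canonical unitary, with $txt^*=\alpha(x)$.

Let $(e_{ab})_{a,b=0}^5$ be the matrix units of $M_6$. Put $e=e_{00}$ and $\hat\rho(g)=\sum_{a,b=1}^5\rho(g)_{ab}e_{ab}$. The projections
\[
z_k=(1-e)^{(0)}\cdots(1-e)^{(k-1)}e^{(k)}\qquad(k\ge0)
\]
are pairwise orthogonal and have traces $\frac16(\frac56)^k$. So they sum strongly to $1$. Define
\begin{equation}\label{pi}
\pi(g)=\sum_{k\ge0}\hat\rho(g)^{(0)}\cdots\hat\rho(g)^{(k-1)}e^{(k)}\in N .
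\end{equation}
The $k$-th term is a unitary representation of $\Gamma$ in $z_kNz_k$. Hence the sum converges strongly and defines a unitary representation. It satisfies
\begin{equation}\label{rec}
\pi(g)=e^{(0)}+\hat\rho(g)^{(0)}\alpha(\pi(g)),
\end{equation}
and $\alpha(\pi(g))$ commutes with $M_6^{(0)}$.

Define $V\in M_{6,5}(\cR)$ by
\[
V_{ab}=e_{ba}^{(0)}\,t\qquad(0\le a\le5,\ 1\le b\le5).
\]
Then $(V^*V)_{bc}=\sum_{a=0}^5t^*e_{ab}^{(0)}e_{ca}^{(0)}t=\delta_{bc}1$, so $V$ is an isometry. By \eqref{rec},
\[
\pi(g)V_{ab}=(\hat\rho(g)e_{ba})^{(0)}\,\alpha(\pi(g))\,t=\sum_{c=1}^5\rho(g)_{cb}\,e_{ca}^{(0)}\,t\,\pi(g)=\sum_{c=1}^5V_{ac}\,\rho(g)_{cb}\,\pi(g).
\]
This is \eqref{rel}. Finally, $\pi(g)e^{(0)}=e^{(0)}$. So $(\pi,V)$ is a self-similar system in the separable algebra
\[
C=C^*(\cU,\pi(\Gamma),t)\subset\cR .
\]

\begin{prop}\label{transfer}
Let $D_i$ be unital $C^*$-algebras, and let $\theta\colon C\to\prod_\omega D_i$ be a nonzero, bounded, real-linear, multiplicative map. Then conclusions {\rm(1)} and {\rm(2)} of Theorem~\ref{A} hold for almost every $i$.
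\end{prop}

\begin{proof}
Suppose first that $\theta$ is unital. Then $u=\theta\circ\pi$ is a bounded representation, and the entrywise image $\theta(V)$ has left inverse $\theta(V^*)$. Relation \eqref{rel} is preserved because $\rho$ has real entries. The element $\theta(e^{(0)})$ is fixed by $u$, and it is nonzero because $1=\sum_ae_{a0}\,e\,e_{0a}$. So $(u,\theta(V))$ is a self-similar system, and Propositions~\ref{exact} and~\ref{infinite} apply.

In general, the nonzero idempotent $\theta(1)$ is similar in $\prod_\omega D_i$ to a projection $p$. Write $p=(p_i)_\omega$ with projections $p_i\in D_i$. After conjugation, $\theta$ is a unital map into $\prod_\omega p_iD_ip_i$. So, for almost every $i$, the algebra $p_iD_ip_i$ is not exact, and $A\otimes p_iD_ip_i$ contains a proper isometry $s_i$. Exactness passes to subalgebras, so $D_i$ is not exact. Also $s_i+1\otimes(1-p_i)$ is a proper isometry in $A\otimes D_i$.
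\end{proof}

The next lemma is a classical gliding hump argument.

\begin{lem}\label{auto}
Every ring homomorphism $\theta$ from $\cR$ to a Banach algebra is bounded and real-linear.
\end{lem}

\begin{proof}
Choose pairwise orthogonal projections $f_n\in\cR$ with $\tau(f_n)=2^{-n}$, for $n\ge1$. Suppose that $\theta$ is unbounded on the unit ball of every $f_n\cR f_n$. Choose contractions $x_n\in f_n\cR f_n$ with $\|\theta(x_n)\|>n\|\theta(f_n)\|$, and let $x=\sum_nx_n$, a strongly convergent sum. Since $x_n=xf_n$, we get $\|\theta(x_n)\|\le\|\theta(x)\|\|\theta(f_n)\|$. This is impossible for large $n$.

So $\theta$ is bounded on the unit ball of some $f_n\cR f_n$. Choose $v_1,\dots,v_{2^n}$ with $v_a^*v_a=f_n$ and $\sum_a v_av_a^*=1$. The identity $y=\sum_{a,b}v_a(v_a^*yv_b)v_b^*$ shows that $\theta$ is bounded on the unit ball of $\cR$. An additive map is $\mathbb Q$-linear, so $\theta$ is continuous, and hence real-linear.
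\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
A nonzero ring homomorphism on $\cR$ does not vanish at $1$, so its restriction to $C$ is nonzero. Apply Lemma~\ref{auto} and Proposition~\ref{transfer}.
\end{proof}

\section{Proof of Theorem \ref{B}}

Proposition~\ref{transfer} gives the assertion about bounded homomorphisms. In particular, $C$ does not embed in $\cO_2^\omega$. An embedding of $C$ in $\prod M_{k_n}/\bigoplus M_{k_n}$ would induce a nonzero $*$-homomorphism to $\prod_\omega M_{k_n}$ for some free ultrafilter $\omega$. So $C$ is not MF. Since $C$ contains $\cU$ and $t$, it is weakly dense in $\cR$.

It remains to prove the structural statements. Put $F=C^*(\pi(\Gamma))$ and $E=C^*(\cU,F)\subset N$. From \eqref{rec} we get
\[
\alpha(\pi(g))=\sum_{a=0}^5\big(e_{a1}\hat\rho(g)^*\big)^{(0)}\,\pi(g)\,e_{1a}^{(0)} .
\]
Together with \eqref{rec}, this shows that $\alpha(E)=E$. The canonical expectation $\cR\to N$ restricts to a faithful conditional expectation $\mathbb E\colon C\to E$ that kills $Et^k$ for $k\ne0$. Hence $C=E\rtimes_\alpha\Z$.

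\smallskip\noindent\emph{Step 1: $E$ is quasidiagonal, simple and monotracial.}
Let $\cU_{[a,b]}$ be the matrix algebra on the sites $a,\dots,b$. For $n,m\ge1$ set
\[
E_n=C^*\big(\cU_{[-n,n-1]},\alpha^n(F)\big),\qquad p_{n,m}=\alpha^n(z_0+\dots+z_{m-1})\in\cU_{[n,n+m-1]}.
\]
By \eqref{rec}, the $E_n$ increase and have dense union in $E$. By \eqref{pi},
\begin{equation}\label{cut}
p_{n,m}\in E_n',\qquad E_np_{n,m}\subset p_{n,m}\,\cU_{[-n,n+m-1]}\,p_{n,m},\qquad\tau(1-p_{n,m})=(5/6)^m .
\end{equation}
Since $p_{n,m}\to1$ strongly as $m\to\infty$, we have $\|xp_{n,m}\|\to\|x\|$ for $x\in E_n$. Thus each $E_n$ is residually finite-dimensional, and so $E$ is quasidiagonal.

A nonzero closed ideal of $E$ contains a nonzero $x\in E_n$ for some $n$. It then contains a nonzero element $xp_{n,m}$ of the simple unital algebra $\cU$, and hence contains $1$. So $E$ is simple.

Any tracial state $\tau'$ on $E$ agrees with $\tau$ on $\cU$. By \eqref{cut}, $|\tau'(x)-\tau(x)|\le2\|x\|(5/6)^m$ for all $x\in E_n$ and all $m$. So $\tau'=\tau$.

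\smallskip\noindent\emph{Step 2: $E$ has tracial rank zero.}
Fix a finite subset of $E$ and $a\in E_+$ of norm one. We need a finite-dimensional subalgebra whose unit $p$ almost commutes with the finite set, which almost contains the compressions of that set by $p$, and for which $1-p$ is equivalent to a projection in $\overline{aEa}$. Projections in $\cU$ are compared by their traces. By \eqref{cut}, it therefore suffices to find a nonzero projection $f\in\cU$ that is equivalent in $E$ to a projection in $\overline{aEa}$.

Choose a positive $b\in E_n$ of norm one with $\|a-b\|<1/4$. Choose $m$ with $\|bp_{n,m}\|>3/4$. Let $f\in\cU$ be the spectral projection of the matrix $bp_{n,m}$ for its largest eigenvalue. Then $fbf\ge\frac34f$, so $faf\ge\frac12f$. Put $v=a^{1/2}f(faf)^{-1/2}$, with the inverse taken in $fEf$. Then $v^*v=f$ and $vv^*\in\overline{aEa}$.

\smallskip\noindent\emph{Step 3: $\alpha$ has the Rokhlin property on $E$.}
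This property says that for each $h$ there are integers $h_1,\dots,h_r\ge h$ satisfying the following. For each finite set $\mathcal G$ and each $\varepsilon>0$ there are projections $f_{l,j}$, for $1\le l\le r$ and $j\in\Z/h_l\Z$, with
\[
\sum_{l,j}f_{l,j}=1,\qquad\|\alpha(f_{l,j})-f_{l,j+1}\|<\varepsilon,\qquad\|[f_{l,j},x]\|<\varepsilon\quad(x\in\mathcal G).
\]
Kishimoto proved that the shift on $\cU$ has this property \cite{Ki1,Ki2}.

The algebra $E_n$ commutes with every site to the left of $-n$. Hence $\|[\alpha^{-k}(y),x]\|\to0$ as $k\to\infty$, for all $y\in\cU$ and $x\in E$. Applying $\alpha^{-k}$, with $k$ large, to Rokhlin projections in $\cU$ therefore gives Rokhlin projections for any finite subset of $E$.

\smallskip\noindent\emph{Step 4: $C$ is simple and monotracial.}
Let $y=\sum_{|k|<h}x_kt^k$ with $x_k\in E$. Take projections as in Step 3 for the set $\mathcal G=\{x_k\}$. As $\varepsilon\to0$,
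\[
\sum_{l,j}f_{l,j}\,y\,f_{l,j}=\sum_{k}\sum_{l,j}f_{l,j}\,x_k\,\alpha^k(f_{l,j})\,t^k\longrightarrow x_0=\mathbb E(y).
\]
By density, for every $y\in C$ the element $\mathbb E(y)$ is a norm limit of sums $\sum_ffyf$ over finite partitions of $1$ into projections.

So every tracial state on $C$ factors through $\mathbb E$, and equals $\tau$ by Step 1. Also, every closed ideal $I$ of $C$ contains $\mathbb E(I)$. If $I\ne0$, then $I\cap E\neq0$ because $\mathbb E$ is faithful, and hence $I=C$. \qed

\begin{rem}
Theorem~\ref{B} shows that the Rokhlin property alone does not force a crossed product by $\Z$ to inherit tracial rank zero. We point out a discrepancy with the literature. The abstract of \cite{LO} states that tracial rank at most one is inherited under the tracial \emph{cyclic} Rokhlin property, with no assumption of nuclearity or approximate innerness. The shift on $\cU$ has that property, and the arguments of Steps 2 and 3 transfer it to $E$. Simple unital separable algebras of tracial rank at most one are quasidiagonal, so that statement cannot hold in this generality. Our $E$ is not exact, since $C$ is not. The example therefore says nothing about the nuclear case, to which the results of \cite{LO} are applied.
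\end{rem}

\section{Consequences and a limitation}

\begin{proof}[Proof of Corollary \ref{C}]
(i) A finite type I von Neumann algebra is a product of matrix algebras over commutative algebras, so it is residually finite-dimensional. This gives (a)$\Rightarrow$(b). It also gives (a)$\Rightarrow$(e), by taking an ultraproduct over the finite sets of finite-dimensional representations.

The implication (b)$\Rightarrow$(c) is immediate. A separable MF algebra embeds, after grouping blocks, in a norm ultraproduct of matrix algebras. Since each matrix algebra embeds in $\cO_2$, we get (c)$\Rightarrow$(d).

If (a) fails, then $M$ has a nonzero summand that is of type $\mathrm{II}_1$ or properly infinite. Such a summand contains a copy of $\cR$. So (d) fails by Theorem~\ref{B}. Also (e) fails by Theorem~\ref{A}, after unitizing the exact algebras if necessary.

(ii) The trace is faithful because it is the restriction of $\tau$. Composing $\tau$ with a conditional expectation $\B(L^2(\cR))\to\cR$ gives a hypertrace for $C$, so the trace is amenable. An MF trace factors through a nonzero $*$-homomorphism to a norm ultraproduct of matrix algebras, and $C$ has no such homomorphism.

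(iii) If $\cR$ is elementarily equivalent to $D$, then $\cR$ embeds in an ultrapower of $D$. By (i), $D$ is not exact.
\end{proof}

In view of \cite{OA1}, one might try to improve Ozawa's theorem in a different way, by making the stably finite algebra $A$ simple. The following observation, which may be known to experts, shows that this is impossible. We use standard facts about $2$-quasitraces, recalled in \cite[Section 1]{BR}.

\begin{prop}\label{simple}
If $G$ is a unital simple stably finite $C^*$-algebra, then $G\otimes\cR$ is stably finite.
\end{prop}

\begin{proof}
The algebra $G$ has a normalized $2$-quasitrace, which induces normalized $2$-quasitraces $\tau_n$ on $G\otimes M_{2^n}$. Their limit $\tau_\omega$ along a free ultrafilter is a $2$-quasitrace on $\prod_n(G\otimes M_{2^n})$. Let $Q$ be the quotient of this product by the closed ideal $\{x:\tau_\omega(x^*x)=0\}$. It has a faithful $2$-quasitrace, so it is stably finite.

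Write $\cR=(\bigcup_nM_{2^n})''$, with trace-preserving expectations $\mathbb E_n\colon\cR\to M_{2^n}$. The maps $\id\otimes\mathbb E_n$ induce a unital completely positive map $\Phi\colon G\otimes\cR\to Q$. It is multiplicative on $G\otimes1$. It is also multiplicative on $1\otimes\cR$, because $\|\mathbb E_n(xy)-\mathbb E_n(x)\mathbb E_n(y)\|_2\to0$ and $\tau_n$ restricts to the usual trace on $1\otimes M_{2^n}$.

The multiplicative domain of $\Phi$ is therefore all of $G\otimes\cR$. A minimal tensor product of simple $C^*$-algebras is simple, so $\Phi$ is an embedding into the stably finite algebra $Q$.
\end{proof}

\end{document}
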